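\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\title[Localization length for monotone potentials]{The weak coupling law of the localization length for quasiperiodic operators with Lipschitz monotone potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

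\begin{abstract}
The operators
$$
(H(x)\psi)(j)=\psi(j+1)+\psi(j-1)+\lambda v(x+j\alpha)\psi(j),
$$
with $v$ Lipschitz monotone on its period and $\alpha$ Diophantine, are known to be localized at every $\lambda>0$. We find the asymptotics of the decay rates of their eigenfunctions as $\lambda\to0$. For almost every $\alpha$, and for every $\alpha$ of bounded type, the proportion of states near $E\in(-2,2)$ whose localization length exceeds $e^{t/\lambda}$ tends to
$$
\exp\Big(-\frac{t^2}{\pi^3(4-E^2)}\Big).
$$
Once the jump of $v$ is normalized to $1$, the limit depends on neither $v$ nor $\alpha$.
\end{abstract}
\maketitle

\section{Introduction}
When localization persists down to zero coupling, the localization length has to diverge, and the manner of this divergence is a basic characteristic of the model. For the one-dimensional Anderson model the length is of order $\lambda^{-2}$, with an explicit coefficient \cite{PF}. Jitomirskaya and Kachkovskiy \cite{JK1} discovered that a class of bounded quasiperiodic potentials is also localized at all couplings. In this paper we find the weak coupling law for that class. It turns out to be very different from the random one.

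We work in the setting of \cite{JK1}. Let
\begin{equation}\label{H}
(H(x)\psi)(j)=\psi(j+1)+\psi(j-1)+V_j\psi(j),\qquad V_j=\lambda v(x+j\alpha),
\end{equation}
act on $\ell^2(\Z)$. Here $v$ is $1$-periodic, $v(0)=0$, $v(1-0)=1$, and for some $\gamma_\pm>0$
\begin{equation}\label{lip}
\gamma_-(y-x)\le v(y)-v(x)\le\gamma_+(y-x),\qquad 0\le x\le y<1 .
\end{equation}
The main theorem of \cite{JK1} states that, for Diophantine $\alpha$, any $\lambda>0$ and a.e.\ $x$, the spectrum is pure point and the eigenfunctions decay, uniformly, at the rate given by the Lyapunov exponent $L(E)$. At small $\lambda$ the theorem leaves this rate undetermined. Its positivity comes from the Kotani-theoretic argument of Damanik and Killip \cite{DK}, which gives no estimate.

The theorem has since been extended to unbounded potentials \cite{Ka}, to the sharp arithmetic range of frequencies \cite{JK2}, and to potentials with flat pieces \cite{JLS}. Cantor spectrum was established in \cite{KPS,JS}. The explicit bound $L\ge\log(\lambda\gamma_-/2e)$ of \cite{Ka,JK2} is void at small coupling. For monotone potentials over the skew-shift, Jian, Shi and Yan \cite{JSY} obtained a uniform positive lower bound at all couplings, whose positivity rests on a compactness argument. These results do not give the behavior of $L$ as $\lambda\to0$.

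We prove that $\lambda\log(1/L(E))$, viewed as a random variable under the density of states, converges in distribution. Conditionally on the energy, the limit is an explicit Rayleigh law (Theorem \ref{main}). Thus almost all eigenfunctions have localization length $e^{t/\lambda}$ with $t$ of order one, and $t$ fluctuates within every fixed energy interval. The limit law has mean $2\pi$.

Let us describe the mechanism. At height $\eta$ above the real axis, $X=\eta/L(E+i\eta)$ plays the role of a renormalized velocity. It decreases with $\eta$, from $\sqrt{4-E^2}$ to $0$. At most scales below the localization length, the operator looks like a free operator with velocity $X$. The resonance with label $k$ turns it into a Dirac operator with a gap of length $\lambda/(\pi|k|)$. This is the value predicted by first order perturbation theory. It stays correct for $|k|\sim e^{t/\lambda}$, long after the solutions have stopped resembling plane waves, because a commutation relation ties the strength of the jump to $1/X$. Each resonance lowers $X$ nearby in an explicit way. Since the gaps fill almost all of $[-2,2]$, these losses account for the whole decrease of $X$. This gives closed equations for the moments of $X$, which can be solved.

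Several ingredients are borrowed. Identity \eqref{kotani} is a form of the basic computation of Kotani theory \cite{Si}. The conflict between a jump and the absence of reflection, used in Section \ref{s:free}, underlies \cite{DK} and \cite{JSY}. The quantity $d_I$ of Section \ref{s:weyl} comes from subordinacy theory \cite{JL,KKL} and also appears in \cite{JSY}. Varying the potential at the jump as a rank one perturbation is an idea of \cite{JK1,KPS}. Section \ref{s:res} uses the commuting pairs of renormalization theory, as in \cite{AK}. The final moment recursion is the one known for exponential functionals of subordinators \cite{BY}.

\section{Preliminaries: the Lyapunov exponent at complex energies}
We assume $0<\lambda\le1$. We write $N$ both for the integrated density of states (IDS) and for the corresponding measure, and $\Sigma\subset[-2,2+\lambda]$ for its support. By minimality and the right continuity of $v$, the spectrum of every $H(x)$ is $\Sigma$. For $z=E+i\eta$ in the upper half-plane $\HH$, put $G(x;z)=\langle\delta_0,(H(x)-z)^{-1}\delta_0\rangle$. The Thouless formula reads
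$$
L(z)=\int\log|z-E'|\,dN(E')\ge0 .
$$
As $\lambda\to0$, the measure $N$ tends weakly to $dN_0=dE/(\pi\sqrt{4-E^2})$, and $L$ tends to the free exponent $L_0$ locally uniformly in $\HH$. Define
$$
F=\frac{L(z)}{\eta},\qquad D=\partial_\eta L=\int_0^1\Im G(x;z)\,dx,\qquad g=1-\frac DF,\qquad K=\lambda F .
$$
Then
\begin{equation}\label{flow}
\frac{\partial\log F}{\partial\log\eta}=-g,\qquad \frac{\partial\log L}{\partial\log\eta}=1-g .
\end{equation}
Since $L$ is the Poisson integral of its boundary values,
\begin{equation}\label{poisson}
F=\frac1\pi\int\frac{L(E')\,dE'}{|z-E'|^2},\qquad gF=\frac2\pi\int\frac{\eta^2L(E')\,dE'}{|z-E'|^4}.
\end{equation}
Hence $0<g<1$, and $F$ decreases in $\eta$. As $L(z)\ge\log\eta$, we have $F(z)\ge1/e$ whenever $L(z)\le1$.

Several statements below concern sequences of pairs $(\lambda,z)$. We suppress the index. The constants in $O(\cdot)$ and $\asymp$ may depend on the sequence, but not on its member.

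\begin{lemma}\label{linear}
Suppose that $g(z)\to0$. Then $F(E+\eta\zeta)/F(z)\to1$ and $g(E+\eta\zeta)\to0$ locally uniformly in $\zeta\in\HH$. Moreover, locally uniformly in $u\in\R$,
$$
N(E+\eta u)-N(E)=L(z)\big(u/\pi+o(1)\big).
$$
\end{lemma}
\begin{proof}
By \eqref{poisson}, $g$ changes by a bounded factor on a hyperbolic ball of bounded radius, and $\eta|\nabla\log F|\le\sqrt{2g}$ by the Cauchy--Schwarz inequality. This gives the first two claims, and also $D(E+\eta\zeta)/F(z)\to1$. So the Poisson integrals of the measures $dN(E+\eta u)/L(z)$ converge to that of $du/\pi$, and the measures converge vaguely.
\end{proof}

We will use the following bound from \cite[Section 3]{JK2}. If $q$ is a continued fraction denominator of $\alpha$, and $N_q(x,E)$ is the eigenvalue counting function of the Dirichlet restriction of $H(x)$ to $[0,q-1]$, then
\begin{equation}\label{count}
|N_q(x,E)-qN(E)|\le C\quad\text{for all }x,E,
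\end{equation}
with an absolute constant $C$.

\section{Main results}
Let $\alpha=[a_0;a_1,a_2,\dots]$ be irrational, with convergents $p_n/q_n$. We assume throughout that
\begin{equation}\label{arith}
\lim_{A\to\infty}\ \limsup_{n\to\infty}\ \frac1n\sum_{j\le n,\ a_j>A}\log a_j=0 .
\end{equation}
This holds for all $\alpha$ of bounded type. It also holds for a.e.\ $\alpha$, by the ergodic theorem for the Gauss map. It implies that $\alpha$ is Diophantine.

\begin{theorem}\label{main}
Let $v$ satisfy \eqref{lip} and let $\alpha$ satisfy \eqref{arith}. For every interval $I$ and every $t\ge0$,
\begin{equation}\label{law}
\lim_{\lambda\to0}N\big\{E\in I\colon L(E)<e^{-t/\lambda}\big\}
=\int_{I\cap(-2,2)}\exp\Big(-\frac{t^2}{\pi^3(4-E^2)}\Big)\frac{dE}{\pi\sqrt{4-E^2}} .
\end{equation}
\end{theorem}

For an eigenfunction $\psi$ with $\|\psi\|_\infty=1$, let $E(\psi)$ be its eigenvalue and $n_0(\psi)$ the leftmost maximum point of $|\psi|$. Proportional eigenfunctions are identified. The localization theorem now takes the following form. Its first part is due to \cite{JK1}, and its second part is new.

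\begin{cor}\label{cor}
Let $v$ and $\alpha$ be as in Theorem \ref{main}.
\begin{enumerate}
\item For a.e.\ $x$, the operator $H(x)$ has pure point spectrum. For every $\delta>0$, all its eigenfunctions satisfy
$$
|\psi(j)|\le C(\delta,\lambda)e^{-(L(E(\psi))-\delta)|j-n_0(\psi)|}.
$$
\item Define the localization length by $1/\xi(\psi)=-\lim_{|j|\to\infty}|j|^{-1}\log(|\psi(j)|+|\psi(j+1)|)$. The density
$$
\lim_{n\to\infty}\frac{\#\{\psi\colon |n_0(\psi)|\le n,\ E(\psi)\in I,\ \xi(\psi)>e^{t/\lambda}\}}{2n+1}
$$
exists and takes the same value for a.e.\ $x$. As $\lambda\to0$, it tends to the right hand side of \eqref{law}.
\end{enumerate}
\end{cor}

\begin{remark}
The limit law of $\lambda\log\xi$ has mean $\frac{\pi^2}2\sqrt{4-E^2}$ at energy $E$, and overall mean $2\pi$. The latter is the value of $t$ at which the lengths $\lambda/(\pi|k|)$, $0<|k|\le e^{t/\lambda}$, add up to $4$. We prove convergence in distribution only, not convergence of the means. We also do not claim that \eqref{arith} is the weakest possible condition.
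\end{remark}

Sections \ref{s:rot}--\ref{s:gaps} contain preparatory estimates. The local analysis is carried out in Sections \ref{s:free} and \ref{s:res}. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{s:proof}.

\section{Irrational rotations and random labels}\label{s:rot}
Let $\|x\|$ be the distance from $x$ to $\Z$. We use the following standard facts without comment (see \cite{Kh} and \cite[Section 4]{JK1}).
\begin{itemize}
\item We have $q_{n+2}\ge2q_n$ and $1/(2q_{n+1})\le|q_n\alpha-p_n|\le1/q_{n+1}$.
\item Any $q_n$ consecutive points of a trajectory cut the circle into arcs with lengths between $\|q_{n-1}\alpha\|$ and $2/q_n$. These points lie within $2/q_n$ of distinct multiples of $1/q_n$.
\item Any $2q_n$ consecutive points meet every half-open arc of length $\|q_{n-1}\alpha\|$.
\end{itemize}

Fix $\tau>0$, let $t$ be uniformly distributed on $[0,\tau]$, and define $n=n(t)$ by $q_n\le e^{t/\lambda}<q_{n+1}$. Put $q_i=1$ for $i<0$.

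\begin{lemma}\label{tight}
For each $j\ge1$, the ratio $q_{n+j}/q_{n-j}$ is tight as $\tau/\lambda\to\infty$. Consequently, for $\sigma>0$ there is $A=A(\sigma/\tau)$ such that, for small $\lambda$, every subinterval of $[0,\tau]$ of length $\sigma$ contains a point $\lambda\log q_i$ with $q_{i+6}\le Aq_i$.
\end{lemma}
\begin{proof}
For large $\tau/\lambda$ we have $n+j\le n_*:=\lceil4\tau/\lambda\rceil$. Also $\PP(n=i)\le\lambda\tau^{-1}\log(1+a_{i+1})$. So for $|l|\le j$ and $A,A'\ge2$,
$$
\PP(a_{n+l}>A')\le\frac C{n_*}\sum_{i\le n_*,\ a_i>A}\log a_i+\frac{C\log A}{n_*}\,\#\{i\le n_*\colon a_i>A'\}.
$$
By \eqref{arith}, this is small if we choose first $A$ and then $A'$ large. Tightness follows. For the second claim, take $A$ with $\PP(q_{n+6}>Aq_n)<\sigma/(2\tau)$, and pick $t$ outside this event in the upper half of the subinterval.
\end{proof}

\begin{lemma}\label{coupling}
Together with $t$, one can define a random energy $E$ and a random integer $k\ne0$ with the following properties. The energy $E$ has law $N$ and is independent of $t$. We have $|k|\le e^{t/\lambda}$, and the variables $e^{t/\lambda}/|k|$ and $e^{t/\lambda}\|1-N(E)-k\alpha\|$ are tight as $\lambda\to0$. Each value $k$ with $0<|k|\le e^{\tau/\lambda}$ has probability
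\begin{equation}\label{lawk}
\PP(k)=\frac{\lambda}{2\tau|k|}\Big(1+O\big(|k|^{-1}+|k|e^{-\tau/\lambda}\big)\Big).
\end{equation}
\end{lemma}
\begin{proof}
Given $t$, choose $|k|$ uniformly in $\{1,\dots,\lfloor e^{t/\lambda}\rfloor\}$ and choose the sign of $k$ by a fair coin. Integration in $t$ gives \eqref{lawk}.

Cut this range greedily into consecutive blocks whose lengths are denominators, and let $q$ be the length of the block containing $|k|$. The blocks shorter than $q_{n-j}$ contain fewer than $q_{n-j}$ integers in total. Hence $e^{t/\lambda}/q$ is tight, by Lemma \ref{tight}.

Given the block and the sign, match the $q$ possible points $k\alpha$ with the cells $[i/q,(i+1)/q)$ so that each point is within $2/q$ of its cell. Choose $\varrho$ uniformly in the cell of $k$. Then $\|\varrho-k\alpha\|\le3/q$, and $\varrho$ is uniform on $[0,1)$ given $t$. Define $E$ by $1-N(E)=\varrho$.
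\end{proof}

\section{Weyl functions and the jump of the potential}\label{s:weyl}
\begin{lemma}\label{ward}
For $z\in\HH$,
\begin{equation}\label{sumrule}
\lambda\int_0^1v'(x)\Im G(x;z)\,dx=\arg\big(1+\lambda G(0;z)\big).
\end{equation}
In particular, $D\le\pi/(\lambda\gamma_-)$, the function $L$ is continuous on $\R$, and
\begin{equation}\label{Llip}
L(E+i\eta)\le L(E)+\frac{\pi\eta}{\lambda\gamma_-}.
\end{equation}
\end{lemma}
\begin{proof}
Let $H_\ell(x)$ be the restriction to $[0,\ell-1]$ and $G^\ell$ its resolvent at $z$. The periodic function $\Im\operatorname{tr}\log(H_\ell(x)-z)$ is piecewise Lipschitz, with derivative $\lambda\sum_jv'(x+j\alpha)\Im G^\ell_{jj}(x)$. At $x=-j\alpha$ the value $V_j$ drops from $\lambda$ to $0$, so the function drops by $\arg(1+\lambda G^\ell_{jj}(-j\alpha))$. Its total change over a period is zero. Dividing by $\ell$ and letting $\ell\to\infty$ gives \eqref{sumrule}. The right hand side is at most $\pi$, which bounds $D$ and the density of $N$.
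\end{proof}

Let $\dist$ be the hyperbolic distance in $\HH$, so that
$$
\tanh\frac{\dist(P,P')}2=\frac{|P-P'|}{|P-\overline{P'}|},\qquad 2\sinh\frac{\dist(P,P')}2=\frac{|P-P'|}{\sqrt{\Im P\,\Im P'}} .
$$
For a solution of $H(x)u=zu$, call $P(j)=-u(j-1)/u(j)$ the {\it point} of $u$ at $j$. It obeys
\begin{equation}\label{riccati}
P(j+1)=-\frac1{P(j)+z-V_j}.
\end{equation}
Let $P^-(j)$ be the point of the solution that is $\ell^2$ at $-\infty$. Let $P^+(j)$ be the complex conjugate of the point of the solution that is $\ell^2$ at $+\infty$; it obeys \eqref{riccati} with $\bar z$ in place of $z$. For $j\le s<j+1$, put
$$
P^-(s)=P^-(j)+(s-j)(z-V_j),\qquad P^+(s)=P^+(j)+(s-j)(\bar z-V_j).
$$
Both points lie in $\HH$, and the usual formula for the Green function becomes
\begin{equation}\label{green}
G(x+j\alpha;z)=-\frac1{P^-(s)-\overline{P^+(s)}}.
\end{equation}
Set $r=\dist(P^+,P^-)$ and $\delta^\pm=\eta/\Im P^\pm$. Real translations and $P\mapsto-1/P$ are isometries, so $r$ is continuous in $s$ and $|\partial_sr|\le\delta^++\delta^-$.

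The integral $\int_0^1\delta^-ds$ equals $\log(\Im P^-(1)/\Im P^-(0))+2\log|u(1)/u(0)|$. Its mean over $x$ is therefore $2L(z)$, and the same holds for $\delta^+$. By \eqref{green}, $(\delta^++\delta^-)(1-\tanh^2(r/2))=4\eta\Im G$. Hence
\begin{equation}\label{kotani}
\int_0^1dx\int_0^1(\delta^++\delta^-)\tanh^2(r/2)\,ds=4g(z)L(z).
\end{equation}

For a real or complex energy, let $S(\cdot,j)$ be the solution with $S(j,j)=0$ and $S(j+1,j)=1$. For a finite interval $I\subset\Z$, let $\mathcal S_I$ be the operator on $\ell^2(I)$ with kernel $S(i,j)1_{i>j}$. It solves the inhomogeneous equation with zero Cauchy data on the left. Let $d_I$ be its Hilbert--Schmidt norm.

By the Cauchy--Binet formula, $d_I^2$ is the Gram determinant on $I$ of two solutions with Wronskian $1$. By Minkowski's determinant inequality, $d_I$ is superadditive in $I$, so $d_I\ge\lfloor|I|/2\rfloor$. For two potentials we have $\mathcal S_I-\mathcal S_I'=\mathcal S_I(V'-V)\mathcal S_I'$, which gives
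\begin{equation}\label{dlip}
|1/d_I-1/d_I'|\le\max_I|V-V'| .
\end{equation}

\begin{lemma}\label{contract}
\begin{enumerate}
\item Suppose that the restriction of $H(x)$ to $I$ has two eigenvalues in $[E-\eta,E+\eta]$. Then the composition of the maps \eqref{riccati} over $I$ sends $\HH$ into the disc $|\zeta|<1/3$ of a suitable unit disc model. In particular, it contracts distances by a factor of at least $3$, and the integral of $\delta^-$ over the sites of $I$ is at least $1$.
\item If two potentials differ by at most $\omega$, then trajectories of \eqref{riccati} with a common initial point in $\HH$ stay within distance $\omega/\eta$.
\end{enumerate}
By symmetry, the same holds for the backward evolution of $P^+$.
\end{lemma}
\begin{proof}
(1) Some unit vector $u$ in the span of the two eigenvectors vanishes at the first site of $I$. Then $u=\mathcal S_I(H_I-z)u$, so $\eta d_I\ge1/\sqrt2$ at energy $z$.

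On solutions, the Hermitian forms $J_j(u)=\Im(u(j)\overline{u(j-1)})$ have determinant $-1/4$ and satisfy $J_{j+1}-J_j=\eta|u(j)|^2$. So the forms at the two ends of $I$ differ by a positive form with determinant $\eta^2d_I^2$. Diagonalize them simultaneously, as $\frac12(|c|^2-|c'|^2)$ and $\frac12(e^a|c|^2-e^{-a}|c'|^2)$. Comparing determinants gives $\sinh(a/2)=\eta d_I$. The image of $\HH$ is the disc of radius $e^{-a}<1/3$ in the coordinate $e^{-a}c'/c$. Finally, the hyperbolic derivative of the composition along $P^-$ is $\exp(-\int\delta^-)$.

(2) The inequality $|P-P'|\le(\omega/\eta)\sqrt{\Im P\Im P'}$ is preserved at each step, because $\sqrt{yy'}+\eta\le\sqrt{(y+\eta)(y'+\eta)}$.
\end{proof}

{\noindent\bf Real energies.} To $E\in\R$ and $P\in\HH$ we associate the solution $\psi$ with $\psi(0)=(\Im P)^{-1/2}$ and $\psi(-1)=-P\psi(0)$. Its point at $j$ has imaginary part $|\psi(j)|^{-2}$. Let $\varphi_j$ be the branch of $\arg\psi(j)$ with $\varphi_0=0$ and increments in $(0,\pi)$. By oscillation theory, for a.e.\ $x$,
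\begin{equation}\label{rot}
\varphi_j/j\to\pi\varrho,\qquad\varrho:=1-N(E).
\end{equation}
Let $u$ solve the equation in which $E-V_j$ is replaced by $E-V_j+w_j$. Write $u=c_j\psi+c_j'\bar\psi$ on $\{j-1,j\}$. Variation of constants gives
\begin{equation}\label{voc}
\binom{c_{j+1}}{c'_{j+1}}=(1+w_jY_j)\binom{c_j}{c'_j},\qquad
Y_j=\frac1{2i}\begin{pmatrix}|\psi(j)|^2&\overline{\psi(j)}^2\\-\psi(j)^2&-|\psi(j)|^2\end{pmatrix}.
\end{equation}
The ratio $c_j'/c_j$ is the coordinate of the point of $u$ in a disc model centered at the point of $\psi$.

We record a consequence. Let the $w_j$ be real, let $u$ be associated with $P'$, and suppose that
\begin{equation}\label{pert}
\varepsilon=\dist(P,P')+\sum_{0\le j<\ell}|w_j||\psi(j)|^2
\end{equation}
is small. Then, for $0\le j\le\ell$, the points of $u$ and $\psi$, and also their angles $\varphi_j$, differ by $O(\varepsilon)$. The constant does not depend on $\ell$.

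\section{Lengths of gaps and a lower bound on the IDS}\label{s:gaps}
For $k\ne0$, let $\Gamma_k=\{E\colon1-N(E)=\{k\alpha\}\}$. This is a closed gap or a single point. Let $E_k$ be its left endpoint.

\begin{lemma}\label{gaps}
The closure of every bounded gap of $\Sigma$ is one of the $\Gamma_k$, and $|\Gamma_k|\le2\lambda\gamma_+/|k|$.
\end{lemma}
\begin{proof}
Let $J$ be a compact interval inside a gap. By \eqref{sumrule}, $1+\lambda G(0;E)\ge0$ in the gap. The inequality is strict, since $G(0;\cdot)$ is strictly increasing there. So $J$ stays outside the spectrum if the value $V_0$ in $H(0)$ is replaced by any number in $[0,\lambda]$.

Make $v$ continuous by linear interpolation on $[1-\varepsilon,1]$. We claim that $J$ lies in a gap of the new family for small $\varepsilon$. Otherwise Johnson's theorem (see \cite{DF}) gives, along a sequence $\varepsilon\to0$, solutions with energies in $J$ such that $\sup|u|=1$ and $|u(0)|\ge1/2$. In the limit we get a nonzero bounded solution, either for some $H(x)$ or for a translate of one of the modifications of $H(0)$ above. This is a contradiction.

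For the new family and $E\in J$, the direction of the solution decaying at $+\infty$ is a continuous map from the circle to the projective line. Let $k$ be its degree. With a suitable orientation, one minus the IDS equals $k\alpha$ modulo $1$ on $J$ (gap labelling, see \cite{DF}). This solution vanishes at the origin for at least $|k|$ phases, and $G(x;E)=0$ at each of them.

Let $\mu(x)$ be the zero of the increasing function $G(x;\cdot)$ in $J$. If there is none, let it be the endpoint of $J$ at which $|G|$ is smaller. Then $\mu$ is Lipschitz and periodic. In the interior of $J$, implicit differentiation gives
$$
\mu'(x)=\lambda\,\frac{\sum_jv'(x+j\alpha)G_{0j}^2}{\sum_jG_{0j}^2}\le\lambda\gamma_+ .
$$
So the total variation of $\mu$ is at most $2\lambda\gamma_+$. Each $E\in J$ is attained at least $|k|$ times, whence $|k||J|\le2\lambda\gamma_+$. In particular, $k$ stays bounded as $\varepsilon\to0$, while the IDS converges to $N$. It remains to let $J$ exhaust the gap.
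\end{proof}

\begin{lemma}\label{lower}
Let $q=q_n\ge4$ and $q_{n+6}\le Aq$. For every $E\in\Sigma$,
$$
N([E-\eta,E+\eta])\ge\frac1{2Aq},\qquad\text{where}\quad\eta=C(\gamma_+)\min\Big\{\frac1q,\ \frac\lambda q+e^{-(q-2)L(E)}\Big\}.
$$
\end{lemma}
\begin{proof}
Let $d$ be the infimum of $d_I$, at energy $E$, over all phases and all intervals of length $3q$. Then $d\ge q$.

Up to sign, the entries of the transfer matrix over $[1,q-2]$ are entries of $\mathcal S_{[0,q-1]}$. So $d_{[0,q-1]}\ge e^{(q-2)L(E)}$ at some phase. This phase lies in a half-open arc on which $V_0,\dots,V_{q-1}$ are continuous, and any $2q$ consecutive points of a trajectory meet that arc. By \eqref{dlip},
$$
1/d\le e^{-(q-2)L(E)}+2\lambda\gamma_+/q .
$$

By Schnol's theorem and continuity in $E$, we may assume that there is a real, nonzero, polynomially bounded solution $u$ at some phase. Divide $\Z$ into blocks of length $q$. There is a block $I_0$ such that the norm of $u$ on each of the six nearest blocks is at most $2\|u\|_{I_0}$, since otherwise $u$ would grow exponentially.

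Let $I$ be the union of the three blocks on one side of $I_0$. Let $w$ be a solution that has Wronskian $1$ with $u$ and is orthogonal to $u$ on $I$. The source $\pm w1_I/\|w\|_I^2$ has norm $\|u\|_I/d_I$. It produces a solution equal to $0$ to the left of $I$ and to $u$ to the right of $I$. Using such sources on both sides of $I_0$, with opposite signs, we get a function $\tilde u$ supported on $7q$ sites and equal to $u$ on $I_0$, with $\|(H-E)\tilde u\|\le Cd^{-1}\|\tilde u\|$.

The same bound, with $Cd^{-1}+\lambda\gamma_+/q$ in place of $Cd^{-1}$, holds on a half-open arc of phases of length $1/(2q_{n+6})$. A trajectory visits this arc with frequency $1/(2q_{n+6})$, at times at least $q_{n+6}\ge8q$ apart. The corresponding translates of $\tilde u$ have disjoint supports, and so do their images under $H-E$. The min-max principle completes the proof.
\end{proof}

\section{Scales at which the operator is asymptotically free}\label{s:free}
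Call a sequence of pairs $(\lambda,z)$ {\it free} if $g(z)\to0$, $L(z)\to0$, and there are indices $n$ such that $q_{n+j}\asymp1/L(z)$ for each fixed $j\ge0$. We may increase $n$ by a bounded amount whenever convenient.

Put $q=q_n$, $P(x)=P^-(0;x)$ and $f(x)=1/\Im P(x)$. Let $\psi_x$ be the solution at phase $x$ and energy $E=\Re z$ associated with $P(x)$, and let $\varphi_j(x)$ be its angles.

\begin{theorem}\label{free}
Along a free sequence, the following hold uniformly in $x$.
\begin{enumerate}
\item $\Im G(x;z)=(\frac12+o(1))f(x)$, $f(0)\asymp F$, and $K\to0$.
\item If $\|x-y\|=O(1/q)$, then $\dist(P(x),P(y))\to0$.
\item For $0\le j=O(q)$, the point of $\psi_x$ at $j$ is within $o(1)$ of $P(x+j\alpha)$. In particular, $|\psi_x(j)|^2=(1+o(1))f(x+j\alpha)$.
\item If $\ell\asymp q$ is a denominator, then
$$
\sum_{j<\ell}|\psi_x(j)|^2=(2+o(1))F\ell,\qquad\sum_{j<\ell}\psi_x(j)^2=o(F\ell),\qquad\varphi_\ell(x)=\pi\ell\varrho+o(1).
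$$
\end{enumerate}
\end{theorem}
\begin{proof}
By Lemma \ref{linear} and \eqref{count}, after increasing $n$ we may apply Lemma \ref{contract}(1) to every interval of length $q$. By Lemma \ref{ward}, $K=\lambda D/(1-g)=O(1)$. Note that $\lambda/\eta\asymp Kq$. Suppose that none of the $V_j$, $|j|\le Wq$, jumps between the phases $x$ and $y$. Then Lemma \ref{contract} gives
\begin{equation}\label{cont}
\dist(P^\pm(s;x),P^\pm(s;y))\le C3^{-W}+CKq\|x-y\|,\qquad0\le s<1 .
\end{equation}

We first show that
\begin{equation}\label{rzero}
\sup_{x,s}r(s;x)\to0 .
\end{equation}
For fixed $W$, the jump phases of these $V_j$ are $c(W)/q$-separated. So, given $\varepsilon>0$, every $x$ lies in an arc $U$ of length $c(\varepsilon)/q<1/(2q)$ on which the distances in \eqref{cont} are at most $\varepsilon$. The arcs $U+j\alpha$, $0\le j<q$, are disjoint. By \eqref{kotani}, there is $y\in U$ for which
$$
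\int_0^q(\delta^++\delta^-)\tanh^2(r/2)\,ds\le4gL/|U|\to0 .
$$
In the variable $\int(\delta^++\delta^-)ds$, the function $r$ is $1$-Lipschitz on an interval of length at least $1$. Hence $r(s;y)\to0$ uniformly on $[0,q]$. It follows that $r(s;x)\le2\varepsilon+o(1)$ for $0\le s<1$, which proves \eqref{rzero}.

(1) By \eqref{green} and \eqref{rzero}, $G=(i/2+o(1))f$. In particular, $\int f=(2+o(1))F$. Across one site, $\Im P^-$ grows by $\eta$ and $\Im P^+$ falls by $\eta$, so $\eta f\to0$ uniformly. At the phases $0$ and $0-0$, the points $P^-(0)$ coincide, while the points $P^+(0)$ differ by $\lambda$. By \eqref{rzero}, this forces $\lambda f(0)\to0$. Now \eqref{sumrule} gives $K\asymp\lambda f(0)$.

(2) The arc between $x$ and $y$ contains $O(W)$ jump phases of the $V_j$ with $|j|\le Wq$. At each of them, $P$ moves by at most $\lambda f(0)$, because the maps \eqref{riccati} do not expand distances. By \eqref{cont}, $\dist(P(x),P(y))=O(W3^{-W}+WK)$. Since $W$ is arbitrary, (2) follows.

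Matching the points of a trajectory with the cells of length $1/\ell$, we deduce that for denominators $\ell\asymp q$
\begin{equation}\label{sumf}
\sum_{j<\ell}f(x+j\alpha)=(1+o(1))\,\ell\int f=(2+o(1))F\ell=O(1/\eta).
\end{equation}

(3) Let $\zeta_j^\pm$ be the coordinates $c_j'/c_j$ of $P^\pm(j)$ relative to $\psi=\psi_x$. Then $\zeta_0^-=0$. As long as $|\zeta^-_j|\le1/2$, we have $|\psi(j)|^2\asymp f(x+j\alpha)$ and $\zeta_j^+-\zeta_j^-=o(1)$. Formula \eqref{voc} with $w_j=\mp i\eta$ gives
$$
\zeta_{j+1}^\pm-\zeta_j^\pm=\pm\frac\eta2\big(\psi(j)+\zeta_j^\pm\overline{\psi(j)}\big)^2(1+o(1)).
$$
So the increments of $\zeta^++\zeta^-$ are $o(\eta f(x+j\alpha))$. By \eqref{sumf} and induction, $\zeta_j^\pm=o(1)$ for all $j=O(q)$.

(4) The first formula follows from (3) and \eqref{sumf}. The second follows by summing the last display over $j$.

For the third, let $\|x-y\|=O(1/q)$ and compare $\psi_x$ with $\psi_y$ on $O(q)$ sites. The potentials differ by $O(\lambda/q)$, except at $O(1)$ sites with $\|x+j\alpha\|=O(1/q)$. At those sites $\lambda|\psi_x(j)|^2=O(K)$. So the quantity \eqref{pert} tends to zero, and $\varphi_j(x)-\varphi_j(y)\to0$. By (3), for $0\le j\le\ell$,
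$$
\varphi_j(x)+\varphi_\ell(x+j\alpha)+o(1)=\varphi_{\ell+j}(x)=\varphi_\ell(x)+\varphi_j(x+\ell\alpha)+o(1).
$$
Hence $\varphi_\ell(x+j\alpha)=\varphi_\ell(x)+o(1)$. The points $x+j\alpha$ are $2/\ell$-dense, so $\varphi_\ell$ is constant up to $o(1)$. Applying (3) after every $\ell$ steps, we get $\varphi_{m\ell}(x)=m(\varphi_\ell(x)+o(1))$ uniformly in $m$. Now \eqref{rot} identifies the constant.
\end{proof}

\section{The Lyapunov exponent near a resonance}\label{s:res}
Since $\int_0^1v'=1$, we can fix trigonometric polynomials $h_i$ with mean zero such that $\|v'-1-h_i\|_{L^1}\le4^{-i}$. Put
$$
h=\sum_{i\ge1}2^i|v'-1-h_i|\in L^1,\qquad\Delta_k=\frac\lambda{2\pi|k|}.
$$

\begin{theorem}\label{res}
Consider a free sequence with $\lambda\to0$, together with integers $k$, such that
\begin{enumerate}
\item $|k|\asymp1/L(z)$ and $\|1-N(E)-k\alpha\|=O(L(z))$;
\item $E\to2\cos\theta_0$, where $\theta_0$ is real and $\theta_0/\pi\notin\Z+\alpha\Z$;
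\item $\int h(x)\Im G(x;z)\,dx=O(F(z))$.
\end{enumerate}
Then there are real numbers $E_*=E_k+O(\Delta_k)$ such that, locally uniformly in $\zeta\in\HH$,
\begin{equation}\label{dirac}
L(E_*+\Delta_k\zeta)=F(z)\Delta_k\big(\Im\sqrt{\zeta^2-1}+o(1)\big),
\end{equation}
where the square root is taken in $\HH$.
\end{theorem}

By Lemma \ref{linear}, $E_k=E+O(\eta)$. By the same lemma and Harnack's inequality, replacing $z$ by $E_k+i\eta$ preserves the hypotheses and multiplies $F$ by $1+o(1)$. So in the rest of this section we assume $E=E_k$, that is, $\varrho=\{k\alpha\}$.

Choose $n$ even and such that $q\ge4|k|$. Put
$$
q'=q_{n+1},\qquad\beta=q\alpha-p_n>0,\qquad\beta'=q'\alpha-p_{n+1}<0 .
$$
Then $q'\beta-q\beta'=1$, and $c\le|k|\beta\le1/4$ for some $c>0$. Modulo $1$, we have $q\varrho=k\beta$ and $q'\varrho=k\beta'$.

By Theorem \ref{free}, the $q$-step transfer matrix at phase $0$ moves $P(0)$ by $o(1)$. Its angle $\pi q\varrho+o(1)$ stays away from $\pi\Z$. So the matrix is elliptic, and its fixed point $P_*$ is within $o(1)$ of $P(0)$. Let $\psi$ be the solution at phase $0$ associated with $P_*$. It satisfies parts (3) and (4) of Theorem \ref{free} with $x=0$. In particular,
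\begin{equation}\label{sumY}
\sum_{j<\ell}Y_j=-iF\ell\diag(1,-1)+o(Fq),\qquad\ell=q,q'.
\end{equation}
The next lemma is the reason why the shape of $v$ does not matter.

\begin{lemma}\label{shape}
For $\ell=q,q'$, uniformly in $|y|\le\beta$,
$$
\sum_{j<\ell}Y_j\int_0^y\big(v'(y'+j\alpha)-1\big)\,dy'=o(F).
$$
\end{lemma}
\begin{proof}
By Theorem \ref{free}, $\|Y_j\|=O(\Im G(y'+j\alpha;z))$. The arcs of integration have bounded overlap. So, by hypothesis (3), replacing $v'-1$ by $h_i$ causes an error $O(2^{-i}F)$. It remains to show that $\sum_{j<\ell}h_i(y'+j\alpha)Y_j=o(Fq)$ for fixed $i$.

Fix a large $W$ and cut $[0,\ell-1]$ into blocks with lengths between $W$ and $2W$. Since $\lambda\to0$, on each block $\psi(j)=c_+e^{ij\theta_0}+c_-e^{-ij\theta_0}+o(|c_+|+|c_-|)$. By hypothesis (2), the sum over the block is $O(|c_+|^2+|c_-|^2)$, with a constant independent of $W$. The sum of $|\psi(j)|^2$ over the block is at least $\frac W2(|c_+|^2+|c_-|^2)$. Hence the whole sum is $O(Fq/W)$.
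\end{proof}

{\noindent\bf Proof of Theorem \ref{res}.}
The first return map of the rotation to $J=[\beta',\beta)$ sends $y\in[0,\beta)$ to $y+\beta'$ in $q'$ steps, and $y\in[\beta',0)$ to $y+\beta$ in $q$ steps. Let $\ell(y)$ be the return time. The intermediate images of these two intervals miss $J$, so they stay away from the discontinuity of $v$.

Let $M_\ell(y;w)$ be the $\ell$-step transfer matrix at phase $y$ and complex energy $E+w$, where $w=O(\Delta_k)$. We write it in the basis formed by $(\psi(0),\psi(-1))$ and its conjugate. Put
$$
R(\theta)=\begin{pmatrix}e^{i\theta}&0\\0&e^{-i\theta}\end{pmatrix},\qquad B(b)=\begin{pmatrix}0&\bar b\\b&0\end{pmatrix},\qquad\varsigma=\frac{\lambda\psi(0)^2}2=O(K).
$$
By Theorem \ref{free},
$$
M_q(0;0)=R(\theta),\qquad M_{q'}(0;0)=R(\theta')\big(\sqrt{1+|b|^2}+B(b)\big),
$$
where $b$, $\epsilon:=\theta-\pi q\varrho$ and $\epsilon':=\theta'-\pi q'\varrho$ all tend to zero.

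{\it Step 1: the commutation relation.} Computing $M_{q+q'}(0;0)$ in two ways gives
\begin{equation}\label{comm}
M_{q'}(\beta;0)M_q(0;0)=M_q(\beta';0)M_{q'}(0;0).
\end{equation}
Apply \eqref{voc} with $w_j=w-V_j(y)+V_j(0)$. On either interval of $J$ we have $\sum|w_j|\|Y_j\|=O(K)$. So \eqref{comm} shows that $M_{q'}(0;0)$ commutes with $R(\theta)$ up to $O(K)$. Since $\sin\theta$ stays away from zero, $b=O(K)$.

The terms of first order are given by \eqref{sumY} and Lemma \ref{shape}. For $y<0$ there is also the jump at $j=0$, which contributes $-\lambda Y_0=i\varsigma\diag(1,-1)+B(-i\varsigma)$. Thus
\begin{equation}\label{pair}
\begin{aligned}
M_{q'}(y;w)&=R\big(\theta'+Fq'(\lambda y-w)\big)(1+B(b))+o(K),&&0\le y\le\beta,\\
M_q(y;w)&=R\big(\theta+\varsigma+Fq(\lambda y-w)\big)(1+B(-i\varsigma))+o(K),&&\beta'\le y<0 .
\end{aligned}
\end{equation}
Substitute these into \eqref{comm} and use $q'\beta-q\beta'=1$. The diagonal entries and the lower left entries give, respectively,
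\begin{equation}\label{relations}
\varsigma=K+o(K),\qquad b(e^{2i\theta}-1)=-i\varsigma e^{2i\theta'}+o(K).
\end{equation}

{\it Step 2: conjugation.} At $w=0$, each return moves $P_*$ by $O(K)$, and its angle is $\theta'+O(K)$ or $\theta+O(K)$. By \eqref{rot}, \eqref{pert} and the ergodic theorem, $\pi\varrho=\beta\theta'-\beta'\theta+O(K/q)$. Equivalently, $\beta\epsilon'-\beta'\epsilon=O(K/q)$. Put $\kappa=\pi k+\epsilon/\beta=\pi k(1+o(1))$. Then, modulo $\pi$,
$$
\theta=\kappa\beta,\qquad\theta'=\kappa\beta'+O(K).
$$
After conjugation by $R(\kappa y)$, the induced cocycle \eqref{pair} becomes $\pm(1+Q(y)+o(K))$, where
$$
Q(y)=i\big(u(y)-F\ell(y)w\big)\diag(1,-1)+B\big(b(y)e^{2i\kappa y}\big).
$$
Here $b(y)=b$ for $y\ge0$ and $b(y)=-i\varsigma$ for $y<0$. The function $u=O(K)$ is real, independent of $w$, and affine on each of the two intervals. So $Q$ has size and total variation $O(K)$.

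By \eqref{relations}, the unknown $b$ drops out of the average:
$$
\int_Jb(y)e^{2i\kappa y}dy=\frac{b(e^{2i\kappa\beta}-1)-i\varsigma(1-e^{2i\kappa\beta'})}{2i\kappa}=-\frac{K}{2\pi k}(1+o(1)).
$$
The modulus of this number is $F\Delta_k(1+o(1))$. Also $\int_J\ell(y)\,dy=1$. Put $w_*=F^{-1}\int_Ju=O(\Delta_k)$. Then the eigenvalues of $\int_JQ$ are
\begin{equation}\label{eig}
\pm F\sqrt{\Delta_k^2-(w-w_*)^2}+o(F\Delta_k).
\end{equation}

{\it Step 3: averaging.} Identify the endpoints of $J$. The return map becomes the rotation with rotation number $[0;1,a_{n+2},a_{n+3},\dots]$. For fixed $i$, its $i$-th denominator $m$ is bounded along the sequence, and $m\ge2^{(i-1)/2}$. By the Denjoy--Koksma inequality, the product over any $m$ consecutive returns is
$$
\pm\Big(1+mK\big(Q_0+O(1/m)+o(1)\big)\Big),\qquad Q_0=\frac1{K|J|}\int_JQ=O(1).
$$
Pass to a subsequence along which $Q_0$ converges, and let $\pm\mu$, with $\mu\ge0$, be the real parts of the eigenvalues of the limit. The exponent of the displayed cocycle, divided by $mK$, tends to $\mu$ if we take the limit along the sequence and then let $i\to\infty$. Indeed, the upper bound follows by using a norm adapted to the limit matrix. For $\mu>0$, the lower bound follows from the invariance of a narrow cone around the expanding eigenvector. For $\mu=0$ it is trivial.

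By Kac's formula, $L(E+w)$ is $|J|$ times the exponent of the induced cocycle. Since $K|J|\asymp F\Delta_k$, formula \eqref{eig} gives \eqref{dirac} with $E_*=E+w_*$.\qed

\section{Proof of Theorem \ref{main}: the moment equations}\label{s:proof}
For small $\lambda$ and $E\in\Sigma$, we have $L(E)\le L(E+i/10)<1$. Put
$$
T(E)=\lambda\log(1/L(E))\in(0,\infty].
$$
For $0\le t<T(E)$, let $z_t(E)$ be the unique point of $E+i(0,\infty)$ at which $L=e^{-t/\lambda}$, and put $X_t(E)=1/F(z_t(E))$. This function decreases in $t$ and is at most $e$. Fix a continuous function $\chi\ge0$ and define
$$
\mathcal M_m(t)=\int_{T>t}\chi X_t^m\,dN,\qquad I_m=\int\chi(E)(4-E^2)^{m/2}dN_0(E),\qquad m\ge0 .
$$
For $m\ge1$, put
\begin{equation}\label{cm}
c_m=\frac2{\pi^2}\int_0^\infty\Big(1-\frac{u^m}{(1+u^2)^{m/2}}\Big)du=\frac{2m}{\pi^2}\int_0^{\pi/2}\sin^m\theta\,d\theta=\frac{2\,\Gamma(\frac{m+1}2)}{\pi^{3/2}\,\Gamma(\frac m2)} .
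\end{equation}
Note that $c_1=2/\pi^2$.

\begin{prop}\label{moments}
For $m\ge1$ and $s>0$, as $\lambda\to0$,
\begin{equation}\label{meq}
\mathcal M_m(s)=I_m-c_m\int_0^s\mathcal M_{m-1}(t)\,dt+o(1).
\end{equation}
Moreover, $\limsup_{\lambda\to0}N\{T\ge\tau\}\le2\pi/\tau$ for every $\tau>0$.
\end{prop}
\begin{proof}
Fix $\tau>0$ and a small $\delta>0$. Let $(t,E,k)$ be as in Lemma \ref{coupling}. On the event $t<T(E)$, put $z=z_t(E)$.

{\it Step 1: Theorem \ref{res} applies with high probability.} If $t\le T-\lambda\log2$, then $F(z)\le2\pi/(\lambda\gamma_-)$ by \eqref{Llip}. By \eqref{flow}, $g\,dt\le\lambda\,d\log F$. So, for every $E$, the integral of $g(z_t)$ over these $t$ is $O(\lambda\log(1/\lambda))$. Hence $g(z)\le\sqrt\lambda$ on $\{t<T\}$, apart from an event of probability $o(1)$.

Next, consider the measure $N_h(S)=\int h(x)\langle\delta_0,1_S(H(x))\delta_0\rangle\,dx$, of total mass $\|h\|_{L^1}$. The Poisson kernel is a mixture of indicators of centered intervals, so
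$$
\frac1{F(z)}\int h(x)\Im G(x;z)\,dx\le\sup_{a>0}\frac{N_h([E-a,E+a])}{N([E-a,E+a])}.
$$
The right hand side is tight, by the weak type maximal inequality for the measure $N$. The variables $|E^2-4\cos^2\pi j\alpha|^{-1}$, $j\in\Z$, are tight because $N_0$ has no atoms. The variables in Lemmas \ref{tight} and \ref{coupling} are tight as well.

Therefore there are events $\Omega\subset\{t<T,\ \delta\tau<t<(1-\delta)\tau\}$, with $\PP(\{t<T\}\setminus\Omega)\le3\delta$, on which $g(z)\le\sqrt\lambda$ and each of these countably many variables stays bounded as $\lambda\to0$. Every sequence of sample points in $\Omega$, with $\lambda\to0$, has a subsequence satisfying the hypotheses of Theorem \ref{res}. So its conclusions hold uniformly on $\Omega$.

{\it Step 2: the losses near resonances.} As $\eta\to0$, the ratio $\eta/L_0(E+i\eta)$ decreases to $(4-E^2)_+^{1/2}$, uniformly on $[-2,3]$ by Dini's theorem. Choose $\eta_0=\eta_0(\lambda)\to0$ so slowly that $1/F(E+i\eta_0)$ has the same uniform limit and $\lambda\log\eta_0\to0$. On $\R\times(0,\eta_0]$, define the positive measures
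$$
d\nu_m=dN(E')\,\partial_\eta\big(F(E'+i\eta)^{-m}\big)\,d\eta .
$$
Then $\nu_m\le me^{m-1}\nu_1$. The total mass of $\nu_1$ is at most $\int\sqrt{4-E^2}\,dN_0+o(1)=4/\pi+o(1)$. Let $\Theta(E',\eta)$ equal $\chi(E')$ if $L(E'+i\eta)\ge e^{-s/\lambda}$, and $0$ otherwise. Then
\begin{equation}\label{total}
\int\Theta\,d\nu_m=I_m-\mathcal M_m(s)+o(1).
\end{equation}

For large $W$, consider the boxes
$$
\mathcal B_k=\{(E',\eta)\colon|E'-E_k|\le W\Delta_k,\ \Delta_k/W\le\eta\le W\Delta_k\}.
$$
Below, $o_*(1)$ denotes a quantity that tends to zero when first $\lambda\to0$ and then $W\to\infty$.

On $\Omega$, we may differentiate \eqref{dirac}, since both sides are harmonic. As in Lemma \ref{linear}, it follows that
\begin{equation}\label{localN}
\frac{dN(E_*+\Delta_ku)}{F(z)\Delta_k}\to\frac{|u|\,1_{|u|>1}\,du}{\pi\sqrt{u^2-1}}\quad\text{vaguely}.
\end{equation}
In particular,
\begin{equation}\label{sharpgap}
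|\Gamma_k|\le(2+o(1))\Delta_k\quad\text{on }\Omega .
\end{equation}
Also, $F(z)/F(E_*+\Delta_k\zeta)\to\Im\zeta/\Im\sqrt{\zeta^2-1}$. On a vertical line $\Re\zeta=u$ with $|u|>1$, this limit increases from $\sqrt{u^2-1}/|u|$ to $1$. Integrating against \eqref{localN}, with $\sqrt{u^2-1}$ as the new variable, we get
\begin{equation}\label{box}
\nu_m(\mathcal B_k)=\frac\lambda{2|k|}X_t(E)^{m-1}\big(c_m+o_*(1)\big)\quad\text{on }\Omega .
\end{equation}
On $\mathcal B_k$ we have $E'=E+o(1)$ and $L\asymp K/|k|$, so that $\lambda\log(1/L)=t+o(1)$.

For small $\lambda$, the boxes of distinct labels $k,k'$ that occur on $\Omega$ are disjoint. Indeed, if they meet, then $|k'|\asymp|k|$, and \eqref{localN} gives $\|(k-k')\alpha\|=O(K/|k|)=o(1/|k|)$. But $0<|k-k'|<q_{n+j}$ for a bounded $j$, so $\|(k-k')\alpha\|\ge1/(2q_{n+j})\ge c/|k|$.

Hence the function $\omega=\sum_k\PP(\Omega\mid k)1_{\mathcal B_k}$ takes values in $[0,1]$. By \eqref{lawk} and \eqref{box},
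\begin{align}
\int\omega\,d\nu_1&=\frac2{\pi^2}\int\min(T,\tau)\,dN+O(\delta\tau)+o_*(1),\label{one}\\
\int\Theta\omega\,d\nu_m&=c_m\int_0^s\mathcal M_{m-1}(t)\,dt+O(\delta\tau)+o_*(1)\qquad(s<\tau).\label{two}
\end{align}
Compare \eqref{one} with the total mass of $\nu_1$ and let $\delta\to0$. This gives $\limsup\int\min(T,\tau)\,dN\le2\pi$, which proves the last claim of the proposition.

{\it Step 3: the gaps fill the interval.} We show that, for $\tau\ge10$,
\begin{equation}\label{fill}
\liminf_{\lambda\to0}\int\min(T,\tau)\,dN\ge2\pi-C/\tau,
\end{equation}
with $C$ independent of $\tau$. By Lemma \ref{gaps}, $\Sigma$ and the sets $\Gamma_k$ cover $[-2+\lambda,2]$. Let $\mathcal U$ be the union of all open intervals $U$ with $|U|\le\sqrt\lambda\,N(U)$. Passing to covers of multiplicity two shows that $|\mathcal U|\le2\sqrt\lambda$.

Fix $A$, $\sigma>0$ and $C_1>0$. For small $\lambda$, Lemma \ref{lower} has the following consequence. If $q=q_i\le e^{\tau/\lambda}$ and $q_{i+6}\le Aq$, then
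\begin{equation}\label{dead}
E'\in\Sigma,\quad T(E')\le\lambda\log q-\sigma\quad\Longrightarrow\quad[E'-C_1\lambda/q,\,E'+C_1\lambda/q]\subset\mathcal U .
\end{equation}
Indeed, in this case $qL(E')\ge e^{\sigma/\lambda}$, and so $e^{-(q-2)L(E')}\le\lambda/q$.

By Lemma \ref{tight}, choose $q_*=q_i$ with $\lambda\log q_*\in[\tau/2,3\tau/4]$ and $q_{i+6}\le Aq_*$, where $A$ does not depend on $\tau$. Consider a point outside $\mathcal U$ that belongs to $\Sigma$, or to some $\Gamma_k$ with $|k|\ge q_*$. It lies within $2\lambda\gamma_+/q_*$ of some $E'\in\Sigma$, and $T(E')>\tau/2-1$ by \eqref{dead}. By Lemma \ref{lower}, the interval $U=(E'-C/q_*,E'+C/q_*)$ satisfies $|U|\le CN(U)$. By Harnack's inequality and \eqref{Llip}, on $U$ we have
$$
L\le CL(E'+i/q_*)\le CL(E')+C/(\lambda q_*),
$$
and therefore $T\ge\tau/2-2$. So the measure of the set of all such points is at most $CN\{T\ge\tau/2-2\}\le C/\tau+o(1)$.

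It remains to consider the $\Gamma_k$ with $|k|<q_*$ that are not contained in $\mathcal U$. By \eqref{lawk} and Lemma \ref{gaps}, their total length is at most
\begin{equation}\label{expect}
2\tau\,\mathbb E\Big[\frac{|k||\Gamma_k|}\lambda\,1_{\Gamma_k\not\subset\mathcal U}\Big]+o(1).
\end{equation}
The random variable here is at most $2\gamma_+$. On $\Omega$ it is at most $1/\pi+o(1)$, by \eqref{sharpgap}. The event $\{t\le T+\delta\tau\}\setminus\Omega$ has probability at most $4\delta$.

We claim that the event $t>T+\delta\tau$ contributes $o(1)$. The inverse of $N$ is monotone and bounded, so its oscillation on a uniformly placed interval of length $a$ has mean $O(a)$. By Lemma \ref{coupling}, it follows that $e^{t/\lambda}\sup_{E'\in\Gamma_k}|E'-E|$ is tight. Apply \eqref{dead} to $E$, with $\sigma=\delta\tau/2$ and with $\lambda\log q\in[t-\delta\tau/2,\,t-\delta\tau/4]$ supplied by Lemma \ref{tight}. Since $e^{t/\lambda}\lambda/q\to\infty$, we get $\Gamma_k\subset\mathcal U$, apart from an event of probability $o(1)$. This proves the claim.

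Thus \eqref{expect} is at most $\frac2\pi\tau\,\PP(t<T)+O(\delta\tau)+o(1)$. Adding up the lengths,
$$
4\le\frac2\pi\int\min(T,\tau)\,dN+\frac C\tau+O(\delta\tau)+o(1).
$$
Letting $\delta\to0$ gives \eqref{fill}.

{\it Step 4: there are no other losses.} By \eqref{one}, \eqref{fill} and the bound on the mass of $\nu_1$,
$$
\int(1-\omega)\,d\nu_1\le C/\tau+O(\delta\tau)+o_*(1).
$$
The same bound, up to a constant, holds for $\int\Theta(1-\omega)\,d\nu_m$. Combine this with \eqref{total} and \eqref{two}. Letting $\lambda\to0$, $W\to\infty$, $\delta\to0$ and $\tau\to\infty$, in this order, we obtain \eqref{meq}.
\end{proof}

{\noindent\bf Proof of Theorem \ref{main}.}
By Proposition \ref{moments}, the images of the measures $\chi\,dN$ under $T$ form a tight family as $\lambda\to0$. By Helly's theorem, every sequence $\lambda\to0$ has a subsequence along which they converge to a measure $\mu$ on $[0,\infty)$, and each monotone function $\mathcal M_m$ converges pointwise. Denote the limits by $\overline{\mathcal M}_m$. Then $\overline{\mathcal M}_0(t)=\mu(t,\infty)$ for a.e.\ $t$, and $\overline{\mathcal M}_m(t)\le e^m\overline{\mathcal M}_0(t)\to0$ as $t\to\infty$. By \eqref{meq},
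$$
I_m=c_m\int_0^\infty\overline{\mathcal M}_{m-1}(t)\,dt,\qquad\overline{\mathcal M}_m(s)=c_m\int_s^\infty\overline{\mathcal M}_{m-1}(t)\,dt .
$$
Iterating, we find $m!\,I_m=c_1\cdots c_m\int t^md\mu$. The product of the constants \eqref{cm} telescopes, and the duplication formula gives
$$
\int t^m\,d\mu(t)=\Gamma\Big(1+\frac m2\Big)\int\chi(E)\big(\pi^3(4-E^2)\big)^{m/2}dN_0(E).
$$
These are the moments of the measure whose tail at $t$ is
$$
\int\chi(E)\exp\Big(-\frac{t^2}{\pi^3(4-E^2)}\Big)dN_0(E).
$$
That measure has Gaussian tails, so it is determined by its moments and equals $\mu$. Since $\chi$ and the sequence were arbitrary, the joint law of $(E,T)$ converges. The limit is absolutely continuous, which yields \eqref{law}.\qed

\medskip
{\noindent\bf Proof of Corollary \ref{cor}.}
Part (1) is the main theorem of \cite{JK1}. The $j$-step transfer matrices have norm at most $e^{(L(E)+o(1))|j|}$, uniformly in the phase \cite{JM}. So no nonzero solution decays at a rate faster than $L(E)$, and therefore $\xi(\psi)=1/L(E(\psi))$.

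For a Borel set $S$, let $n_S(x)$ be the number of eigenfunctions of $H(x)$ with $n_0(\psi)=0$ and $E(\psi)\in S$. By translation covariance and completeness of the eigenfunctions,
$$
\int n_S\,dx=\sum_j\int\sum_{\substack{n_0(\psi)=0\\E(\psi)\in S}}\frac{|\psi(j)|^2}{\|\psi\|_2^2}\,dx=\int\sum_{E(\psi)\in S}\frac{|\psi(0)|^2}{\|\psi\|_2^2}\,dx=N(S).
$$
By the ergodic theorem, the density in part (2) equals $N\{E\in I\colon L(E)<e^{-t/\lambda}\}$ for a.e.\ $x$. It remains to apply Theorem \ref{main}.\qed

\end{document}
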